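\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{rmk}{Remark}

\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Q}{\mathbb Q}
\newcommand{\PP}{\mathbb P}
\newcommand{\g}{\mathfrak g}
\newcommand{\bb}{\mathfrak b}
\newcommand{\n}{\mathfrak n}
\newcommand{\ft}{\mathfrak t}
\newcommand{\pp}{\mathfrak p}
\newcommand{\mm}{\mathfrak m}
\newcommand{\uu}{\mathfrak u}
\newcommand{\zz}{\mathfrak z}
\newcommand{\OO}{\mathcal O}
\newcommand{\pa}{\partial}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\ad}{\operatorname{ad}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\Opb}{\overline{\operatorname{Op}}}
\newcommand{\ppart}{(\!(t)\!)}

\begin{document}

\title{Every meromorphic connection on a curve has an oper structure}
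\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $G$ be a complex connected reductive group. We show that every meromorphic $G$-connection on a curve, reducible or not, admits a non-degenerate generic oper structure. This is the global form of a theorem of Frenkel and Zhu, and it answers a question of Arinkin. We also show that the homology of the space of extended oper structures is unchanged on passing to a Levi quotient. Together with the geometric Langlands theorem, this proves the contractibility conjecture of Beraldo, Kazhdan and Schlank for all groups and all local systems.
\end{abstract}

\maketitle

\section{Introduction}

Let $G$ be a connected reductive group over $\C$ with Lie algebra $\g$, and let $K$ be the function field of a smooth connected projective complex curve $X$. Frenkel and Zhu \cite{FZ} proved that every $G$-connection over $\C\ppart$ can be brought to oper form. We prove the same over $K$, with no assumption on the group or on the connection.

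Fix a non-constant $t\in K$ and put $\pa=d/dt$. Since $G$-bundles on $\Spec K$ are trivial, a \emph{meromorphic $G$-connection} on $X$ is an operator $\nabla=\pa+A$ with $A\in\g(K)$. The group $G(K)$ acts on these by gauge transformations
\[
g\nabla g^{-1}=\pa+\Ad_gA-(\pa g)g^{-1}.
\]
We call $\nabla$ \emph{irreducible} if no gauge transformation moves $A$ into $\pp(K)$ for a proper parabolic subalgebra $\pp\subset\g$.

Choose a maximal torus and a Borel subgroup $T\subset B$, and let $N$ be the unipotent radical of $B$. Let $\alpha_i$, $i\in I$, be the simple roots, and let $f_i\in\g_{-\alpha_i}$ be non-zero. A point $s=gB$ of $(G/B)(K)=G(K)/B(K)$ is an \emph{extended oper structure} on $\nabla$ if
\begin{equation}\label{oper}
g^{-1}\nabla g=\pa+\sum_{i\in I}\psi_if_i+b,\qquad \psi_i\in K,\quad b\in\bb(K).
\end{equation}
It is an \emph{oper structure} (cf.\ \cite{BD}) if moreover all the $\psi_i$ are non-zero.

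Our main result is the following.

\begin{thm}\label{main}
Every meromorphic $G$-connection on $X$ has an oper structure.
\end{thm}

For $GL_n$ this is the cyclic vector lemma \cite{De}. For general $G$, Arinkin \cite{Ar} proved that an extended oper structure always exists. This gives Theorem \ref{main} for irreducible $\nabla$, and he left the reducible case open. For classical groups he refers to work of Kazhdan and Schlank; the existence statement in \cite{BKS} covers classical groups and semisimple connections without poles. We prove Theorem \ref{main} without using these results or that of \cite{FZ}. The idea of deforming from a Higgs field, used in \S\ref{secirr}, is Arinkin's. What we add to it is control of a branch point in the limit, and this is what gives access to reducible connections.

Our second result concerns the space $\Opb(\nabla)$ of all extended oper structures on $\nabla$, as defined in \cite{BKS} and recalled in \S\ref{sechom}. Homology is taken with rational coefficients.

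\begin{thm}\label{levi}
Let $P\subset G$ be a parabolic subgroup with Levi quotient $M$. Let $\nabla=\pa+A$ with $A\in\pp(K)$, and let $\nabla_M$ be the induced $M$-connection. Then the natural embedding $\Opb(\nabla_M)\to\Opb(\nabla)$ induces an isomorphism on homology.
\end{thm}

\begin{cor}\label{contr}
For every $G$ and every flat $G$-bundle on $X$, the space of extended oper structures is homologically contractible.
\end{cor}

Beraldo, Kazhdan and Schlank \cite{BKS} proved this for classical groups and conjectured it for the exceptional ones. For irreducible flat bundles it is a consequence of the geometric Langlands theorem \cite{GLC4,GLC5}. Theorem \ref{levi} reduces the general case to that one, so Corollary \ref{contr}, unlike our two theorems, depends on \cite{GLC4,GLC5}. We do not prove contractibility for irreducible connections with poles. By Theorem \ref{levi}, that is the only case of a meromorphic connection which remains.

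\begin{rmk}
Apply Theorem \ref{main} to a flat $G$-bundle on $X$. The $B$-reduction extends over $X$ and the $\psi_i$ have finitely many zeros. At each zero the oper has a regular singularity, by formula \eqref{local} below. This confirms the expectation stated in \cite[Remark 3]{FZ}. The case $X=\PP^1$ also recovers the main theorem of \cite{FZ}, because a connection over $\C\ppart$ is gauge equivalent to one with Laurent polynomial coefficients (see \cite{BV}, and compare \cite[\S 7]{Ar}).
\end{rmk}

\begin{rmk}
The cyclic vector lemma holds over every differential field of characteristic zero with non-zero derivation \cite{CK}. One may ask whether Theorem \ref{main} does too, for split $G$. We show in \S\ref{secreal} that it does not, for any simple group outside type $A$.
\end{rmk}

\section{Branch points of oper structures}

Extended oper structures on $\nabla$, and their non-degeneracy, depend only on the induced connection for the adjoint group. We therefore assume that $G$ is adjoint. Put $r=|I|$ and $f=\sum_if_i$.

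Call $x\in X$ \emph{ordinary} for $\nabla$ if $t$ and $A$ are regular at $x$ and $z=t-t(x)$ is a local coordinate there. An oper structure $s$ extends to a morphism $X\to G/B$, so in \eqref{oper} we may take $g\in G(\OO_x)$. The integers $\lambda_i=\ord_x\psi_i\ge0$ do not depend on this choice. We call $\lambda=(\lambda_i)$ the \emph{type} of $s$ at $x$.

Define $\mu(\lambda)\in\ft$ by $\alpha_i(\mu(\lambda))=\lambda_i+1$, and $h\in T(K)$ by $\alpha_i(h)=z\psi_i$. Then \eqref{oper} gives
\begin{equation}\label{local}
z\cdot hg^{-1}\nabla gh^{-1}=z\pa+f-\mu(\lambda)+zb',\qquad b'\in\bb(\OO_x).
\end{equation}

We shall deduce Theorem \ref{main} from two propositions. The first says that on an irreducible connection any type can be achieved.

\begin{prop}\label{irr}
Let $\nabla$ be irreducible and let $\lambda\in\mathbb Z_{\ge0}^I$. Outside any given finite subset of $X$ there is an ordinary point $x$ such that $\nabla$ has an oper structure of type $\lambda$ at $x$.
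\end{prop}

For $J\subset I$ let $\pp_J=\mm\oplus\uu$ be the parabolic subalgebra containing the \emph{opposite} Borel subalgebra whose Levi factor $\mm\supset\ft$ has simple roots $\alpha_j$, $j\in J$. Thus $f_i\in\uu$ for $i\notin J$. A connection with coefficient in $\pp_J(K)$ acts on $\uu(K)$ by the adjoint action. The second proposition says that one branch point of generic type makes these $f_i$ generate $\uu(K)$.

\begin{prop}\label{cyc}
Let $\nabla^0=\pa+\sum_{i\in I}\psi_if_i+b$, where $b\in(\bb\cap\mm)(\OO_x)$ and $\ord_x\psi_i=\lambda_i\in\mathbb Z_{\ge0}$ at an ordinary point $x$. Suppose that the positive roots take pairwise distinct values on $\mu(\lambda)$. Then no proper $\nabla^0$-stable $K$-subspace of $\uu(K)$ contains all the $f_i$, $i\notin J$.
\end{prop}

\section{Proof of the main theorem}

Choose a minimal $J$ such that, after a gauge transformation, $A\in\pp_J(K)$. Write $\nabla=\nabla_M+a$, with $\nabla_M$ an $M$-connection and $a\in\uu(K)$. By minimality $\nabla_M$ is irreducible.

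Number the simple roots so that $I=\{1,\dots,r\}$ and $J=\{1,\dots,k\}$. Choose positive integers $m_1,\dots,m_k$ with $m_j>6\sum_{l<j}m_l$. By Proposition \ref{irr} for the adjoint group of $M$, there is a point $x$, ordinary for $\nabla$, such that after a gauge transformation by $M(\OO_x)$ we have
\[
\nabla_M=\pa+\sum_{j\in J}\psi_jf_j+b,\qquad b\in(\bb\cap\mm)(\OO_x),\quad \ord_x\psi_j=m_j-1 .
\]
If $J=I$ we are done, so assume $J\ne I$. Let $\Spec R$ be an affine neighbourhood of $x$ consisting of points ordinary for $\nabla$. For $\phi\in R^{I\setminus J}$ put $a_\phi=\sum_{i\notin J}\phi_if_i$. It suffices to find $\phi$, with all $\phi_i\neq0$, such that $\nabla_M+a$ is gauge equivalent to $\nabla_M+a_\phi$.

We first make this a finite system of equations. Grade $\uu=\bigoplus_{d\ge1}\uu_d$ by giving $f_i$ degree $1$ for $i\notin J$ and degree $0$ for $i\in J$. Let $\tau\in\C^\times$ act on $\uu_d$ by $\tau^d$. The operator $\ad\nabla_M$ preserves each $\uu_d(R)$. Its cokernel is the first de Rham cohomology of a connection on an affine curve, so it is finite-dimensional. Choose graded $\C$-subspaces $H,\Xi\subset\uu(R)$ complementary to the image and to the kernel of $\ad\nabla_M$ respectively. Given $y\in\uu(R)$, consider the equation
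\begin{equation}\label{normal}
\nabla_M+y=e^{\xi}(\nabla_M+\eta)e^{-\xi},\qquad \xi\in\Xi,\quad\eta\in H .
\end{equation}
In degree $d$ it reads $y_d=\eta_d-[\nabla_M,\xi_d]+\cdots$, where the omitted terms are polynomial in the components of $\xi$, $\pa\xi$, $\eta$ of degree less than $d$. Hence it has a unique solution, which depends polynomially on $y$ in any finite-dimensional subspace. Put $\kappa(y)=\eta$. By uniqueness, $\kappa(0)=0$ and $\kappa$ is $\C^\times$-equivariant. If $\kappa(y)=\kappa(y')$, then $\nabla_M+y$ and $\nabla_M+y'$ are gauge equivalent. So it is enough to prove that
\[
\Phi:(R\setminus\{0\})^{I\setminus J}\to H,\qquad \Phi(\phi)=\kappa(a_\phi),
\]
is surjective.

\emph{Step 1: a zero of $\Phi$ of generic type.} Let $n=\dim H$, and choose $m_{k+1},\dots,m_r$ with $m_i>6\sum_{l<i}(m_l+n)$. Let $\phi_i$ range over the span of $z^{m_i-1},\dots,z^{m_i-1+n}$. In the product of these spans, the zero set of $\kappa(a_\phi)$ contains the origin and is cut out by $n$ equations. So it has an irreducible component of codimension at most $n$. Each subspace $\{\phi_i=0\}$ has codimension $n+1$. Hence there is $\phi^0$ with all $\phi_i^0\ne0$ and $\Phi(\phi^0)=0$.

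Put $\nabla^0=\nabla_M+a_{\phi^0}$, and let $\lambda$ be its type at $x$. We have $m_i\le\lambda_i+1\le m_i+n$, so $\lambda_i+1>6\sum_{l<i}(\lambda_l+1)$ for all $i$. The coefficients of a positive root in terms of the simple roots lie between $0$ and $6$. Therefore the positive roots take distinct values on $\mu(\lambda)$, and Proposition \ref{cyc} applies to $\nabla^0$.

\emph{Step 2: $\Phi$ is a submersion at $\phi^0$.} We have $\nabla^0=e^\xi\nabla_Me^{-\xi}$ with $\xi\in\Xi$. Differentiating \eqref{normal} shows that the differential of $\kappa$ at $a_{\phi^0}$ sends $y$ to the class of $\Ad_{e^{-\xi}}y$ in $\operatorname{coker}(\ad\nabla_M)\cong H$. Since $\Ad_{e^{-\xi}}$ intertwines $\ad\nabla^0$ with $\ad\nabla_M$, we must show that
\begin{equation}\label{span}
\uu(R)=\sum_{i\notin J}Rf_i+[\nabla^0,\uu(R)] .
\end{equation}
Let $\mathcal W$ be the $R$-span of the elements $(\ad\nabla^0)^pf_i$, for $p\ge0$ and $i\notin J$. The quotient $\uu(R)/\mathcal W$ is a finitely generated $R$-module with a connection, hence is projective. It has rank zero by Proposition \ref{cyc}, so $\mathcal W=\uu(R)$. For $\rho\in R$, integration by parts gives
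\[
\rho\,(\ad\nabla^0)^pf_i\equiv(-1)^p(\pa^p\rho)f_i \pmod{[\nabla^0,\uu(R)]}.
\]
This proves \eqref{span}.

Restrict $\Phi$ to a finite-dimensional subspace containing $\phi^0$ on which its differential is still surjective. We see that the image of $\Phi$ contains a neighbourhood of $0$ in $H$. This image is stable under $\C^\times$, which acts on $H$ with positive weights. So it is all of $H$, and Theorem \ref{main} follows from the two propositions.\qed

\section{Proof of Proposition \ref{irr}}\label{secirr}

We construct an oper structure on a Higgs field, with type $\lambda$ at $c+1$ points. We then deform it to $\nabla$ in such a way that only $c$ zeros of the $\psi_i$ move. One of the $c+1$ points is not hit in the limit.

Complete $f$ to a principal $\mathfrak{sl}_2$-triple with $e\in\n$. We use the following results of Kostant \cite{Ko}. The slice $f+\g^e$ maps isomorphically onto $\g/\!/G$; the action map $N\times(f+\g^e)\to f+\bb$ is an isomorphism; and $G\times(f+\g^e)\to\g$ is smooth with image the set of regular elements. Also, $\ad f$ is injective on $\bb$. Looking at the component of lowest height, one deduces that no element of $\sum_i\C^\times f_i+\bb$ commutes with a non-zero element of $\bb$.

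Choose an effective divisor $D$ such that $L=\Omega_X(D)$ is globally generated and $A\,dt\in\g\otimes H^0(L)$. A morphism $s:X\to G/B$ defines a subbundle of Borel subalgebras $\bb_s\subset\g\otimes\OO_X$, with quotient $\mathcal T_s=s^*T_{G/B}$. The $B$-stable lines $\C f_i\subset\g/\bb$ define line subbundles $\mathcal L_{i,s}\subset\mathcal T_s$. For $\hbar\in\C$ and $\Theta\in\g\otimes H^0(L)$, the expressions
\[
\hbar\,g^{-1}dg+\Ad_{g^{-1}}\Theta\mod\bb,
\]
for local lifts $g$ of $s$, glue to a section of $\mathcal T_s\otimes L$. Let $E=(E_i)_{i\in I}$ be effective divisors. We say that $s$ is \emph{$E$-adapted} to $(\hbar,\Theta)$ if this section has zero image in
\[
\mathcal C_{s,E}=(\mathcal T_s\otimes L)\Big/\bigoplus_i\mathcal L_{i,s}\otimes L(-E_i).
\]
In that case we denote its components by $\psi_i\in H^0(\mathcal L_{i,s}\otimes L)$.

The non-regular elements have codimension $3$ in $\g$. So a general $\Theta_0\in\g\otimes H^0(L)$ is regular at every point of $X$, and semisimple outside a finite set $\Sigma$. Its centralizer $\zz\subset\g\otimes\OO_X$ is a subbundle of rank $r$. Choose distinct points $y_1,\dots,y_n\notin\Sigma$ with
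\[
H^1(X,\zz(Y))=0,\qquad Y=y_1+\dots+y_n,
\]
and put $c=nr$. Choose distinct ordinary points $x_0,\dots,x_c$ outside $\Sigma$, $Y$, $D$ and the given finite set.

\begin{lem}\label{witness}
There is a morphism $s^0$, $0$-adapted to $(0,\Theta_0)$, such that each $\psi_i$ has order $0$ at the points of $\Sigma$, order $1$ at the points of $Y$, and order $\lambda_i$ at $x_0,\dots,x_c$.
\end{lem}

\begin{proof}
Trivialize $L$ near the points in question. Let $\mathcal Y$ be the $K$-variety of those $gB$ for which $\Ad_{g^{-1}}\Theta_0\in\sum_i\mathbb G_mf_i+\bb$. The group $B$ acts freely on $\sum_i\mathbb G_mf_i+\bb$, with slice $f+\g^e$. So $\mathcal Y$ is a torsor under the centralizer $Z$ of $\Theta_0$, which is a torus over $K$.

The field $K$ and its completions $K_y$ are $C_1$, so $H^1$ of every torus over them vanishes \cite[Ch.~III, \S2]{Se}. Thus $\mathcal Y\cong Z$. Write $Z$ as the quotient of a quasi-trivial torus $Z'$ by a subtorus. Then $Z'(K_y)\to Z(K_y)$ is onto, and $Z'$ is open in an affine space. It follows that $\mathcal Y(K)$ is dense in any finite product of the $\mathcal Y(K_y)$.

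The orders of the $\psi_i$ are locally constant on $\mathcal Y(K_y)$, so it suffices to find local solutions. At $y\in\Sigma$, Kostant's theorem shows that $\Theta_0$ is $G(\widehat\OO_y)$-conjugate to an element of $f+\g^e(\widehat\OO_y)$. At $y\notin\Sigma$, it is conjugate to some $\theta\in\ft(\widehat\OO_y)$ with $\theta(y)$ regular. The set $\theta+\n^-(\widehat\OO_y)$ is a single $N^-(\widehat\OO_y)$-orbit. It contains $\theta+\sum_i\psi_if_i$ for arbitrary $\psi_i\in\widehat\OO_y$.
\end{proof}

Let $E_i=\operatorname{div}(\psi_i)-Y$, with the $\psi_i$ of Lemma \ref{witness}. This is an effective divisor disjoint from $Y$. Put $\Theta_\tau=\tau A\,dt+(1-\tau)\Theta_0$. Let $\mathcal Z\subset\mathbb A^1\times\operatorname{Mor}(X,G/B)$ be the closed subscheme of pairs $(\tau,s)$ such that $s$ is $E$-adapted to $(\tau,\Theta_\tau)$.

\begin{lem}\label{smooth}
The projection $\mathcal Z\to\mathbb A^1$ is smooth at $(0,s^0)$.
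\end{lem}

\begin{proof}
Write $s=s^0$. Since $\hbar=0$ at this point, the linearization of the equations with respect to $s$ is the $\OO_X$-linear map
\[
\ell:\mathcal T_s\to\mathcal C_{s,E},\qquad \xi\mapsto[\Theta_0,\xi].
\]
We claim that $\ell$ is surjective and that $H^1(X,\ker\ell)=0$.

For surjectivity it is enough that $[\Theta_0(y),\g]+\bb_{s,y}=\g$ for every $y$. Dually, we need $\zz_y$ to meet the nilradical of $\bb_{s,y}$ trivially. If $y\notin\Sigma$, this holds because $\zz_y$ is a Cartan subalgebra. If $y\in\Sigma$, it holds because no $\psi_i$ vanishes at $y$.

The sheaf $\ker\ell$ has rank $r$. The map $\zz\to\mathcal T_s$ lands in $\ker\ell$, and it is injective wherever no $\psi_i$ vanishes. At $y\in Y$ all the $\psi_i$ vanish, so $\bb_{s,y}$ contains the regular semisimple element $\Theta_0(y)$, and hence contains $\zz_y$. Therefore the map extends to $\zz(Y)\to\mathcal T_s$. The extension still lands in $\ker\ell$, since $\mathcal C_{s,E}$ is locally free near $Y$. So $\ker\ell$ contains $\zz(Y)$ with torsion quotient, and its $H^1$ vanishes.

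Now consider a lifting problem along an extension of Artin local $\C$-algebras with one-dimensional kernel. Locally on $X$ the morphism to $G/B$ lifts, and a lift fails to be $E$-adapted by a section of $\mathcal C_{s,E}$. Changing the lift by $\xi\in\mathcal T_s$ changes this section by $\ell(\xi)$. Hence the $E$-adapted lifts exist locally and form a torsor under $\ker\ell$. This torsor is trivial, which proves the lemma.
\end{proof}

By Lemma \ref{smooth} there is a smooth connected curve $S\to\mathcal Z$ through $(0,s^0)$ on which $\tau$ is not constant. Choose a point $p$ of its smooth completion with $\tau(p)=1$. Shrink $S$ so that $p\notin S$, and so that $\tau(q)\ne0$ and all $\psi_i\neq0$ for every $q\in S$. Put $S'=S\cup\{p\}$. For $q\in S'$ let
\[
\nabla_q=\pa+\frac{\Theta_{\tau(q)}}{\tau(q)\,dt},\qquad\text{so that }\nabla_p=\nabla .
\]
For $q\in S$ we have an oper structure $s_q$ on $\nabla_q$. The rational map $S'\times X\dashrightarrow G/B$ is regular at the generic point of $\{p\}\times X$. Its restriction $s_p$ is an extended oper structure on $\nabla$. Since $\nabla$ is irreducible, $s_p$ is an oper structure.

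For $q\in S$ we have $\operatorname{div}\psi_i=E_i+F_i(q)$, with $F_i(q)$ effective of degree $n$. The map $F=\sum_iF_i:S\to\operatorname{Sym}^cX$ extends to $S'$. One of the points $x_0,\dots,x_c$ does not lie in $F(p)$; call it $x$. We finish by showing that $s_p$ has type $\lambda$ at $x$.

Recall the Drinfeld--Sokolov lemma (\cite{DS}; see also \cite[\S4.2]{Fr}): over any differential $\C$-algebra $(\mathcal R,\delta)$, an operator $\delta+f+b$ with $b\in\bb(\mathcal R)$ is $N(\mathcal R)$-conjugate to a unique operator $\delta+f+v$ with $v\in\g^e(\mathcal R)$. We take $\delta=z\pa$, where $z=t-t(x)$. After normalizing the $\psi_i$ by $T$, every oper structure has a well-defined canonical form $v$. If it has type $\lambda'$ at $x$, apply the lemma to \eqref{local} over $\OO_x$. As $\delta$ maps $\OO_x$ into its maximal ideal, we find that $v$ is regular at $x$ and that $f+v(x)$ is conjugate to $f-\mu(\lambda')$, hence to $-\mu(\lambda')$. The element $\mu(\lambda')$ is dominant, so $v(x)$ and $\lambda'$ determine each other.

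Let $v$ be the canonical form of the whole family; it is a rational map $S'\times X\dashrightarrow\g^e$. We examine it in a small neighbourhood of $(p,x)$ that misses the graph of $F$. Away from $\{p\}\times X$ and $S'\times\{x\}$ it is regular, because the $z\psi_i$ are units there. At the generic point of $\{p\}\times X$ the $z\psi_i$ are again units. So $v$ is regular there, and restricts to the canonical form of $s_p$. Along $S'\times\{x\}$ each $\psi_i$ vanishes to order exactly $\lambda_i$. So \eqref{local} holds over the local ring of this divisor, and $v$ is regular at its generic point and restricts to the constant that corresponds to $\lambda$. A rational function on a smooth surface with no polar divisor through a point is regular at that point. Thus $v$ is regular at $(p,x)$, and $v(p,x)$ is the constant corresponding to $\lambda$. Hence $s_p$ has type $\lambda$ at $x$.\qed

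\section{Proof of Proposition \ref{cyc}}

Let $\mathcal W\subset\uu(K)$ be a $\nabla^0$-stable subspace containing the $f_i$, $i\notin J$, and put $\mu=\mu(\lambda)$. The element $h$ of \eqref{local} preserves $\uu(K)$ and the lines $Kf_i$. The module $\Ad_h(\mathcal W)\cap\uu(\OO_x)$ is a direct summand of $\uu(\OO_x)$, and is stable under the operator \eqref{local}. Its fibre $W\subset\uu$ at $x$ therefore has dimension $\dim_K\mathcal W$, contains the $f_i$ for $i\notin J$, and is stable under $\ad(f-\mu)$. We must show that $W=\uu$.

We use Lusztig's canonical basis of the adjoint representation (\cite{Lu}; see \cite[Theorem 2.7.2]{Ge}). It provides non-zero vectors $u_\beta\in\g_{-\beta}$, for the positive roots $\beta$, such that
\[
[f_j,u_\beta]=c_{j\beta}\,u_{\beta+\alpha_j}\quad\text{with $c_{j\beta}>0$ whenever $\beta+\alpha_j$ is a root.}
\]
Let $\Delta$ be the set of positive roots $\beta$ with $u_\beta\in\uu$. The operator $\ad(f-\mu)$ on $\uu$ is triangular, with the distinct eigenvalues $\beta(\mu)$, $\beta\in\Delta$. If $W\ne\uu$, the annihilator of $W$ contains an eigenvector $\omega\in\uu^*$ of the transposed operator, with eigenvalue $\beta(\mu)$ say. The numbers $\omega_\gamma=\omega(u_\gamma)$ satisfy
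\begin{equation}\label{rec}
(\beta-\gamma)(\mu)\,\omega_\gamma=\sum_{j:\ \gamma+\alpha_j\in\Delta}c_{j\gamma}\,\omega_{\gamma+\alpha_j},\qquad\gamma\in\Delta .
\end{equation}
By descending induction on height, $\omega_\gamma=0$ unless $\gamma\le\beta$, and $\omega$ is determined by $\omega_\beta$. Normalize $\omega_\beta=1$.

If $\gamma<\beta$ are positive roots, then $(\beta-\gamma)(\mu)>0$, and $\gamma+\alpha_j$ is a root $\le\beta$ for some $j$. To see the latter, choose $\alpha_j$ in the support of $\beta-\gamma$ with $(\beta-\gamma,\alpha_j)>0$. Then $\gamma+\alpha_j$ or $\beta-\alpha_j$ is a root, and we conclude by induction on the height of $\beta-\gamma$.

So \eqref{rec} gives $\omega_\gamma>0$ for every $\gamma\le\beta$ in $\Delta$. The support of $\beta$ contains some $\alpha_i$ with $i\notin J$. For this $i$ we get $\omega(f_i)\ne0$, although $f_i\in W$. This contradiction proves the proposition, and completes the proof of Theorem \ref{main}.\qed

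\section{The homology of the space of extended oper structures}\label{sechom}

We now prove Theorem \ref{levi} and Corollary \ref{contr}. We stratify $\Opb(\nabla)$ by the position relative to $P$, and show that only the closed stratum contributes to homology. A Lefschetz-type count of equations is also the basis of \cite{BKS}, where it is applied to quadrics in a projective space.

We may assume that $B\subset P$. Choose a dominant cocharacter $\gamma$ of $T$ such that $\pp$ is the sum of the non-negative weight spaces of $\gamma$ in $\g$, and identify $M$ with the centralizer of $\gamma$.

An $S$-point of the prestack $\Opb(\nabla)$ is a map to $G/B$, defined on an open subset of $S\times X$ that meets every fibre over $S$, which satisfies \eqref{oper} along $X$. Two such maps are identified if they agree on a smaller open set of this kind. The homology of a prestack is the homology of the colimit of the chain complexes of the schemes mapping to it.

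We use the following presentation. Let $V$ be an irreducible representation of $G$ with regular highest weight, so that $G/B\subset\PP(V)$. Choose an affine open $\Spec R\subset X$ consisting of ordinary points. Let $Q_j\subset\PP(V\otimes R)^{j+1}$ consist of the tuples $([v^0],\dots,[v^j])$ such that the $v^l$ are proportional over $K$ and define an extended oper structure. Here $\PP(V\otimes R)$ is the ind-projective space of complex lines in $V\otimes R$. The conditions are homogeneous polynomial identities in the $v^l$ and $\pa v^l$, so $Q_j$ is closed. Clearing denominators shows that $Q_0\to\Opb(\nabla)$ is surjective locally in the Zariski topology. Up to nilpotents, $Q_\bullet$ is its \v Cech nerve. Thus the homology of $\Opb(\nabla)$ is that of the simplicial ind-variety $Q_\bullet$.

Let $V=\bigoplus_mV_m$ be the grading by $\gamma$. Let $Q_j^m\subset Q_j$ be the locus where the lowest non-zero component of the $v^l$ has degree $m$. The unions $\bigcup_{m'\ge m}Q_j^{m'}$ are closed. The top component $V_{\rm top}$ is an irreducible $M$-module, and $\PP(V_{\rm top})$ meets $G/B$ in $P/B$, the flag variety of $M$. So $Q_\bullet^{\rm top}$ is the corresponding presentation of $\Opb(\nabla_M)$.

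Let $Z=\bigcup_nZ_n$ be an ind-variety, that is, a countable increasing union of closed subvarieties. Call $Z$ \emph{acyclic} if its Borel--Moore homology $\varinjlim_nH^*_c(Z_n,\Q)^\vee$ vanishes in all degrees. For ind-projective varieties this homology is the ordinary one. By the long exact sequences of closed subsets, Theorem \ref{levi} follows from the next proposition.

\begin{prop}\label{strata}
For $m\neq{\rm top}$ and every $j$, the ind-variety $Q_j^m$ is acyclic.
\end{prop}

We need two standard facts.

\begin{lem}\label{top}
\emph{(a)} If $F\subset\mathbb A^a$ is cut out by $b$ equations, then $H^i_c(F,\Q)=0$ for $i<a-b$.

\emph{(b)} If all fibres of a morphism of ind-varieties $\pi:Z\to S$ over complex points are acyclic, then $Z$ is acyclic.
\end{lem}

\begin{proof}
(a) The complement of $F$ is covered by $b$ smooth affine open sets of dimension $a$, so its cohomology vanishes above degree $a+b-1$. By Poincar\'e duality its compactly supported cohomology vanishes in degrees $\le a-b$. Now use the long exact sequence.

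(b) We may assume that $S$ is a variety. Put $\pi_n=\pi|_{Z_n}$, and fix $n$ and $q$. For $n'\ge n$, the set of points at which $R^q\pi_{n'!}\Q\to R^q\pi_{n!}\Q$ is non-zero is constructible. These sets decrease with $n'$ and have empty intersection. Since $\C$ is uncountable, they are empty for large $n'$. Hence, given $i$ and $n$, the map $H^i_c(Z_{n'})\to H^i_c(Z_n)$ vanishes on the graded pieces of the Leray filtration for large $n'$. A composite of $i+1$ such maps is zero.
\end{proof}

\begin{proof}[Proof of Proposition \ref{strata}]
Taking components of degree $m$ defines a morphism $Q_j^m\to\PP(V_m\otimes R)^{j+1}$. By Lemma \ref{top}(b) it is enough to treat a non-empty fibre $F$, say over $([\bar v^0],\dots,[\bar v^j])$. We normalize the points of $F$ by $v^l_m=\bar v^l$.

The point $[\bar v^0]$ is the limit of $\gamma(\tau)[v^0]$ as $\tau\to0$, so it is a $\gamma$-fixed point of $(G/B)(K)$. Hence $\bar v^l=\rho_l\,g\,v_w$, where $\rho_l\in K^\times$, $g\in M(K)$, and $v_w$ is the extremal vector attached to an element $w$ of the Weyl group. Put $d_\beta=\langle\beta,\gamma\rangle$ for a root $\beta$, and
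\[
\Gamma=\{\beta: d_\beta>0,\ w^{-1}\beta<0\},\qquad
\Gamma_0=\{\beta\in\Gamma: -w^{-1}\beta\text{ is simple}\}.
\]
The set $\Gamma_0$ is not empty. Otherwise $w^{-1}\gamma$ would be dominant, hence equal to $\gamma$, and $m$ would be the top degree.

Let $\uu_w=\bigoplus_{\beta\in\Gamma}\g_\beta$. By the Bruhat decomposition, the points of $F$ have the form
\[
v^l=\rho_l\,g\,e^\xi v_w\quad(0\le l\le j),\qquad \xi=(\xi_\beta)\in\uu_w(K).
\]
The map $\xi\mapsto e^\xi v_w$ is a closed embedding $\uu_w\to V$, being a free orbit of a unipotent group. So $\xi$ and $v^0$ are polynomial functions of each other, with coefficients in $K$. Two conditions on $\xi$ describe $F$.

The first is that $v^l\in V\otimes R$. Let $\Sigma\subset\Spec R$ be a finite set outside which $g$ and the $\rho_l^{\pm1}$ are regular. The condition forces $\xi$ to be regular on $\Spec R\setminus\Sigma$, with poles on $\Sigma$ of order at most some constant $\epsilon$. For such $\xi$, it amounts to the vanishing of a fixed finite set of Laurent coefficients of the $v^l$ at the points of $\Sigma$.

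The second is the oper condition. Write $e^{-\xi}g^{-1}\nabla ge^\xi=\pa+A(\xi)$, so that $A(\xi)\in\pp(K)$. We need $A(\xi)_\beta=0$ whenever $-w^{-1}\beta$ is positive and not simple. For $d_\beta<0$ this is automatic. For $d_\beta=0$ it does not involve $\xi$, and so it holds because $F$ is non-empty. There remain the equations
\begin{equation}\label{eqs}
A(\xi)_\beta=0,\qquad\beta\in\Gamma\setminus\Gamma_0 .
\end{equation}
Give $\xi_\alpha$ and $\pa\xi_\alpha$ the weight $d_\alpha$. Since $g^{-1}\nabla g$ has coefficient in $\pp(K)$, each $A(\xi)_\beta$ is a polynomial in these variables, with coefficients in $K$, all of whose monomials have weight at most $d_\beta$.

Let $D_\infty$ be the reduced divisor $X\setminus\Spec R$. Exhaust $F$ by the closed subvarieties $F_n$ on which $\xi_\beta\in H^0(X,\OO(nd_\beta D_\infty+\epsilon\Sigma))$ for all $\beta\in\Gamma$. For such $\xi$ we have $A(\xi)_\beta\in H^0(X,\OO(nd_\beta D_\infty+D'))$, with a divisor $D'$ independent of $n$. By Riemann--Roch, the first condition and \eqref{eqs} cut out $F_n$ in an affine space of dimension $a_n$ by $b_n$ equations, where
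\[
a_n-b_n=n\deg D_\infty\sum_{\beta\in\Gamma_0}d_\beta+O(1).
\]
This tends to infinity, so $F$ is acyclic by Lemma \ref{top}(a).
\end{proof}

\begin{proof}[Proof of Corollary \ref{contr}]
We use the following theorem: for an irreducible flat bundle on $X$ with adjoint structure group, the space of generic oper structures is homologically contractible. This statement is Conjecture 4.5.7 of \cite{GLC4}. It is shown there to be equivalent to the geometric Langlands conjecture (Corollary 4.5.5; see Remark 4.5.12 for the comparison with \cite{BKS}), and that conjecture is proved in \cite{GLC5}.

Given a flat $G$-bundle, choose a flat reduction at the generic point to a parabolic subgroup $P$, with $P$ minimal. The reduction extends over $X$, and the induced flat $M$-bundle on $X$ is irreducible. All extended oper structures on it are therefore oper structures. By the theorem just quoted, applied to the adjoint group of $M$, the space $\Opb(\nabla_M)$ is homologically contractible. By Theorem \ref{levi}, so is $\Opb(\nabla)$.
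\end{proof}

\section{Connections over the real numbers}\label{secreal}

The proof of Theorem \ref{main} uses that $\C$ is algebraically closed. Outside type $A$ this cannot be avoided, even on the punctured disc.

\begin{prop}
Let $G$ be a split simple group over $\R$, not of type $A$. There is $A_0\in\g(\R)$ such that $\pa_t+t^{-2}A_0$ has no extended oper structure over $\R\ppart$, and hence none over $\R(t)$.
\end{prop}

\begin{proof}
For a Borel subalgebra $\bb'$ with nilradical $\n'$, put $H(\bb')=\{y\in\g:[y,\n']\subset\bb'\}$. Thus $H(\bb)$ is spanned by $\bb$ and the $f_i$. An extended oper structure is represented by some $g\in G(\R[[t]])$, since $G/B$ is proper. The coefficient of $t^{-2}$ in \eqref{oper} then gives a real Borel subalgebra $\bb'$ with $A_0\in H(\bb')$. So it is enough to find $A_0$ for which no such $\bb'$ exists.

Suppose that $A_0$ lies in a standard Levi subalgebra $\mathfrak l$, the centralizer of a cocharacter $\gamma$. The set of $\bb'$ with $A_0\in H(\bb')$ is closed and $\gamma$-stable. If it has a real point, then taking a limit gives a $\gamma$-fixed real point $\bb'$. In that case $\bb'\cap\mathfrak l$ is a real Borel subalgebra of $\mathfrak l$ with the same property. Every connected Dynkin diagram not of type $A$ contains $B_2$, $G_2$ or $D_4$, so we may assume that $\g$ has one of these types.

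Let $(V,q)$ be the orthogonal representation of dimension $5$, $7$ or $8$ respectively. There is an orthogonal decomposition $V=V_+\oplus V_-$, with $q$ positive definite on $V_+$ and negative definite on $V_-$, and an element $A_0\in\g(\R)$ which is zero on $V_+$ and an orthogonal complex structure on $V_-$. This is clear for $\mathfrak{so}(3,2)$ and $\mathfrak{so}(4,4)$. For $G_2$, write the imaginary split octonions as $\operatorname{Im}\mathbb H\oplus\mathbb H\ell$ and take the derivation $a+b\ell\mapsto(ib)\ell$.

Suppose that $A_0\in H(\bb')$ with $\bb'$ real, and let $v=v_++v_-$ be a real highest weight vector for $\bb'$. Then $v$ and $A_0v$ lie in the sum of the two highest weight spaces, which is isotropic. Now $q(A_0v)=q(v_-)$, so $v_-=0$. Then $q(v)=0$ forces $v=0$, a contradiction.
\end{proof}

\end{document}
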